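\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Rem}{Remark}[section]
\newtheorem{Claim}{Claim}[section]
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\done}{\begin{flushright}$\Box$\end{flushright}}

\begin{document}
\title{Non-separating hypersurfaces and Hofer's distance from autonomous Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Polterovich and Shelukhin conjectured that every closed symplectic manifold has Hamiltonian diffeomorphisms which are arbitrarily far, in Hofer's metric, from all autonomous ones. We prove the conjecture whenever some non-separating hypersurface can be displaced by a symplectic isotopy. It therefore holds for every closed K\"ahler manifold with ${b_1>0}$, for every symplectic Lefschetz fibration over a surface of positive genus, and for the product of an arbitrary closed symplectic manifold with the two-torus. No asphericity or monotonicity is assumed. The proof bounds the spectral spread from below on a large finite cover by means of a Mayer--Vietoris property, without locating any periodic orbit.
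\end{abstract}

\section{Introduction}
\subsection{Background}
A Hamiltonian diffeomorphism is autonomous if a time-independent function generates it. Such diffeomorphisms are rare on a small scale: their complement contains a set which is open and dense in Hofer's metric. Polterovich and Shelukhin \cite{PS} proved this for closed symplectically aspherical manifolds, using an invariant called the spectral spread, and Sugimoto \cite{Su} proved it for all closed symplectic manifolds.

These theorems do not exclude that the whole Hamiltonian group lies within a bounded distance of the autonomous diffeomorphisms. The Polterovich--Shelukhin conjecture says that this never happens (\cite{PS} Conjecture 1.1, \cite{MS} Problem 22). It is now known for all closed surfaces: see \cite{PS} for genus at least four, \cite{C} for genus two and three, \cite{K} for the torus and \cite{PS2} for the sphere. The last two proofs are two-dimensional in nature. In higher dimensions, the literature covers products with a surface of higher genus \cite{PS,PSt,Z} and a class of manifolds with very large fundamental group \cite{W}. In this paper we prove the conjecture under a geometric condition which requires neither a product structure nor a non-abelian fundamental group.

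\subsection{Main results}
Throughout, ${(M,\omega)}$ is a closed connected symplectic manifold of dimension ${2n>0}$, and ${S^1=\RR/\ZZ}$. A function ${H\in C^{\infty}(S^1\times M)}$ defines a vector field by ${\omega(X_H,\cdot)=-dH}$. Its flow is ${\phi_H^t}$, and ${\phi_H=\phi_H^1}$. The maps $\phi_H$ form the group ${\Ham(M,\omega)}$, and those with $H$ independent of time form the subset ${\Aut(M,\omega)}$. Hofer's metric is
\begin{equation*}
\rho(\phi,\psi)=\inf\{\|H\| \ | \ \phi_H=\phi\psi^{-1}\},\qquad \|H\|=\int_0^1(\max H_t-\min H_t)\,dt .
\end{equation*}
The conjecture states that
\begin{equation*}
\mathrm{aut}(M,\omega)=\sup_{\phi\in\Ham(M,\omega)}\rho(\phi,\Aut(M,\omega))
\end{equation*}
is always infinite. The basic higher-dimensional result is the following. It was proved in \cite{PS} for symplectically aspherical $N$ and in \cite{Z} in general.

\begin{Thm}[Polterovich--Shelukhin, Zhang]
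If $S$ is a closed surface of genus at least four and $N$ is a closed symplectic manifold, then ${\mathrm{aut}(S\times N)=\infty}$.
\end{Thm}

We replace the product structure by the following condition.

\begin{Def}
A closed connected two-sided hypersurface ${\Sigma\subset M}$ is called movable if ${M\setminus\Sigma}$ is connected and there is a symplectic isotopy ${\{\psi_t\}_{t\in[0,1]}}$ with ${\psi_0=\mathrm{id}}$ and ${\psi_1(\Sigma)\cap\Sigma=\emptyset}$.
\end{Def}

\begin{Thm}
\begin{enumerate}
\item Assume that ${(M,\omega)}$ contains a movable hypersurface. Then there are ${F,G\in C^{\infty}(M)}$ and ${C>0}$ such that
\begin{equation*}
\rho\big(\phi_G^t\phi_F^t,\Aut(M,\omega)\big)\ge \frac{t}{2}-C\qquad\textrm{for all }t\ge0 .
\end{equation*}
In particular, ${\mathrm{aut}(M,\omega)=\infty}$.
\item ${(M,\omega)}$ contains a movable hypersurface in each of the following cases.
\begin{enumerate}
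\item Some symplectic vector field is transverse to a non-empty closed hypersurface.
\item ${(M,\omega)}$ is K\"ahler and ${b_1(M)>0}$.
\item There are a smooth map $\pi$ from $M$ onto a closed oriented surface and a non-separating simple closed curve $\gamma$ in that surface, such that ${d\pi}$ is surjective with symplectic kernel at each point of ${\pi^{-1}(\gamma)}$.
\item ${M=M'\times N}$, where $M'$ contains a movable hypersurface and $N$ is any closed connected symplectic manifold.
\end{enumerate}
\end{enumerate}
\end{Thm}

Case (b) covers all irregular smooth projective varieties, with any K\"ahler form, and all tori with a constant symplectic form. Case (c) covers all symplectic fibrations and symplectic Lefschetz fibrations over surfaces of positive genus. In particular, the conjecture holds for ${T^2\times N}$ for every closed symplectic manifold $N$. We know of no earlier published proof even for ${T^4}$ or ${T^2\times S^2}$.

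\begin{Rem}
The linear rate in (1) is optimal, since ${\rho(\phi_G^t\phi_F^t,\mathrm{id})\le t(\|F\|+\|G\|)}$. We do not settle the full conjecture. A movable hypersurface forces ${b_1(M)\ge2}$ (see Claim 4.1), so Theorem 1.2 says nothing about ${\mathbb{C}P^n}$, for example.
\end{Rem}

Theorem 1.1 is proved by listing the periodic orbits of an egg-beater map in a well-chosen free homotopy class. A free subgroup of the fundamental group keeps the list short, and the K\"unneth formula takes care of $N$. Neither tool is available here. We show instead that a small spectral spread forces certain continuation maps to vanish (Lemma 2.3). Roughly speaking, a Floer class of ${\phi^2}$ then cannot be confined to one set during the first period and to a disjoint set during the second. We contradict this with the sets $\Sigma$ and ${\psi_1(\Sigma)}$. The isotopy $\psi_t$ is not Hamiltonian, but on a large finite cover it becomes Hamiltonian on the region that matters.

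The Mayer--Vietoris property which we use is due to Varolgunes \cite{V}. Covering spaces and non-Hamiltonian displacement are old tools in Hofer's geometry; see \cite{LP}.

The second section recalls the Floer theory we need and states three lemmas, which are proved in the third section. The fourth section contains the proof of Theorem 1.2.

\section{Floer homology and spectral spread}
\subsection{Floer homology and spectral invariants}
We use the Floer homology of contractible orbits with rational coefficients, which is defined on every closed symplectic manifold by virtual techniques \cite{FO,LT,FOOO}. For non-degenerate $H$, the complex ${CF(H)}$ is generated by capped orbits ${[u,x]}$. It is filtered by the action
\begin{equation*}
\mathcal{A}_H([u,x])=-\int_{D^2}u^*\omega+\int_0^1H(t,x(t))\,dt
\end{equation*}
and completed in the direction of decreasing action. For ${I=[p,q)}$ with ${-\infty\le p<q<\infty}$, we write ${HF^I(H)}$ for the homology of ${CF^{<q}(H)/CF^{<p}(H)}$. If ${p=-\infty}$, we also write ${HF^{<q}(H)}$.

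On the chain level we use two features of the construction. First, a coefficient of a boundary operator, a continuation map, a chain homotopy or a PSS map vanishes if the corresponding compactified moduli space is empty. Second, a moduli space consisting of one regular solution contributes ${\pm1}$.

Write ${H\succeq K}$ if ${\int_0^1\min(H_t-K_t)\,dt\ge0}$, and ${H\succ K}$ if this inequality is strict. For ${H\succeq K}$ there is a continuation map ${HF^I(H)\to HF^I(K)}$, and these maps are functorial. Unnamed maps between Floer groups are always continuation maps. For an arbitrary smooth $H$, we define ${HF^I(H)}$ as the direct limit of ${HF^I(H')}$ over the non-degenerate ${H'\succ H}$. This agrees with the previous definition if $H$ is non-degenerate.

For a constant ${d\ge0}$ we have ${HF^I(H-d)=HF^{I+d}(H)}$, and the continuation map from ${HF^I(H)}$ to this group is induced by the identity of the complex. Therefore
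\begin{equation}\label{zero}
HF^I(H)\to HF^I(K)\ \textrm{ is zero if $I$ has length $E$ and }H\succeq K+E .
\end{equation}

The PSS map \cite{PSS,FOOO} identifies quantum homology with the total Floer homology ${HF(H)}$, compatibly with continuation. For ${H=0}$ it respects the filtrations, so that ${HF^{<q}(0)\to HF(0)}$ is injective. The spectral invariant ${c(\xi,H)}$ of a quantum homology class ${\xi\ne0}$ is the infimum of all $q$ such that $\xi$ comes from ${HF^{<q}(H)}$. Let ${(H\sharp K)_t=H_t+K_t\circ(\phi_H^t)^{-1}}$. The following properties are standard \cite{Sc,O,FOOO}.
\begin{itemize}
\item[(S1)] ${c(\xi,H)}$ is finite, and ${c(\xi,H)-c(\xi,K)\le\int_0^1\max(H_t-K_t)\,dt}$.
\item[(S2)] ${c(\xi,H)}$ depends on $H$ only through ${\int_0^1\int_MH_t\,\omega^n dt}$ and the homotopy class of the path ${\{\phi_H^t\}}$ with fixed ends.
\item[(S3)] If ${\xi,\eta\in H_*(M;\mathbb{Q})}$ have non-zero intersection product, then ${c(\xi*\eta,0)=0}$ and ${c(\xi*\eta,H\sharp K)\le c(\xi,H)+c(\eta,K)}$.
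\end{itemize}

We record two consequences. Suppose that ${H\succeq K}$ and that ${HF^I(H)\to HF^I(K)}$ vanishes for every $I$ of length $E$. For ${q>c(\xi,H)}$, lift $\xi$ to ${HF^{<q}(H)}$. The image of the lift in ${HF^{<q}(K)}$ vanishes in ${HF^{[q-E,q)}(K)}$, so it comes from ${HF^{<q-E}(K)}$. In this situation, therefore,
\begin{equation}\label{gap}
c(\xi,H)\ge c(\xi,K)+E .
\end{equation}

Next, identify two Hamiltonians if they have the same data in (S2). The classes ${\cl{H}}$ form a group under $\sharp$, and ${c(\xi,\cdot)}$ is a function on this group. We have ${\cl{K}\cl{H}\cl{K}^{-1}=\cl{H\circ\phi_K^{-1}}}$. Moving ${\cl{H}}$ to the right end of a product and applying (S1), we get
\begin{equation}\label{erase}
c(\xi,x\cl{H}y)\le c(\xi,xy)+\int_0^1\max H_t\,dt
\end{equation}
for all group elements ${x,y}$.

\subsection{Spectral spread}
Let ${H^{\sigma}(t,x)=H(t+\frac12,x)}$. Rotating the loops and all auxiliary data by half a turn gives an isomorphism
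\begin{equation*}
R:HF^I(H)\longrightarrow HF^I(H^{\sigma}),
\end{equation*}
which commutes with continuation maps. The Hamiltonian ${H^{(2)}(t,x)=2H(2t,x)}$ is invariant under $\sigma$, so $R$ acts on its Floer homology.

\begin{Def}[spectral spread \cite{PS,Su}]
If ${H^{(2)}}$ is non-degenerate, ${w_2(H)}$ is the supremum of $0$ and of all ${d\ge0}$ such that
\begin{equation*}
HF^I(H^{(2)})\xrightarrow{\ R-\mathrm{id}\ }HF^I(H^{(2)})\longrightarrow HF^I(H^{(2)}-d)
\end{equation*}
is non-zero for some bounded interval $I$. For other $H$, ${w_2(H)}$ is defined by continuity.
\end{Def}

We quote the following properties, proved for all closed symplectic manifolds in \cite{Su}, Lemma 2.1.

\begin{Lem}[Polterovich--Shelukhin, Sugimoto]
${w_2(H)}$ depends only on ${\phi_H}$, vanishes if ${\phi_H}$ is autonomous, and satisfies ${|w_2(H)-w_2(K)|\le2\|H-K\|}$. Hence ${w_2(\phi)\le2\rho(\phi,\Aut(M,\omega))}$.
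\end{Lem}

\begin{Rem}
The composition in Definition 2.1 vanishes for ${d>w_2(H)}$ even if ${H^{(2)}}$ is degenerate. Indeed, the direct limit can be computed along non-degenerate ${H_i^{(2)}}$ with ${H_i\to H}$, and ${d>w_2(H_i)}$ for large $i$.
\end{Rem}

\subsection{Three lemmas}
Fix a smooth function ${\nu\ge0}$ on $S^1$ with support in ${(0,\frac14)}$ and integral $1$. For ${A_1,\dots,A_4\in C^{\infty}(M)}$, put
\begin{equation*}
[A_1,A_2,A_3,A_4](t,x)=\sum_{j=1}^4\nu\Big(t-\frac{j-1}{4}\Big)A_j(x) .
\end{equation*}
This Hamiltonian runs the four flows one after another. Its class is ${\cl{A_4}\cl{A_3}\cl{A_2}\cl{A_1}}$, and $\sigma$ sends it to ${[A_3,A_4,A_1,A_2]}$.

The first lemma is a filtered form of the chain-level Mayer--Vietoris property in \cite{V}. We include a proof, following the argument given there.

\begin{Lem}
Let ${P,Q\ge0}$ be smooth functions on $M$ with disjoint supports, and let $A$ be a linear combination of ${1,P,Q}$. Fix three of the four entries of the bracket, and write ${H(B)}$ for the bracket whose remaining entry is $B$. If
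\begin{equation*}
z_1\in HF^I(H(A-P)),\qquad z_2\in HF^I(H(A-Q))
\end{equation*}
have the same image in ${HF^I(H(A-P-Q))}$, then they are the images of one element of ${HF^I(H(A))}$. In particular, if $z_1$ vanishes in ${HF^I(H(A-P-Q))}$, then it comes from ${HF^I(H(A))}$.
\end{Lem}

The second lemma is our obstruction to being close to an autonomous diffeomorphism. It holds on every closed symplectic manifold.

\begin{Lem}
Let ${a_1,a_2:M\to[0,1]}$ be smooth functions with disjoint supports, let ${Y\in C^{\infty}(M)}$ and let ${E>0}$. Put
\begin{equation*}
W_1=E(1-a_1),\qquad W_2=E(1-a_2),\qquad W=E(1-a_1-a_2) .
\end{equation*}
If ${d>w_2(\phi_Y\phi_W)}$ and $I$ has length $E$, then the map
\begin{equation*}
HF^I([W_1,Y,2W_2,Y])\longrightarrow HF^I([0,Y,0,Y]-d)
\end{equation*}
is zero.
\end{Lem}

The third lemma says that on a large cover, the level sets of a circle-valued function support their homology class in the sense of spectral invariants.

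\begin{Lem}
Let ${f:M\to\RR/\ZZ}$ be smooth with ${[df]\ne0}$, and let ${h>0}$. Then the following holds for all sufficiently large integers $m$. Let ${\widehat{M}\to M}$ be any connected finite cover on which $f$ lifts to ${\hat f:\widehat{M}\to\RR/2m\ZZ}$, and let ${\xi\in H_{2n-1}(\widehat{M};\mathbb{Q})}$ be the class of a regular level of $\hat f$. If ${k:\RR/2m\ZZ\to[0,h]}$ is smooth and vanishes near $0$ and near $m$, then
\begin{equation*}
c(\xi,k\circ\hat f)\le0 .
\end{equation*}
\end{Lem}

\section{Proof of Lemmas 2.2--2.4}
\subsection{Proof of Lemma 2.2}
Put ${H_0=H(A)}$, ${H_1=H(A-P)}$, ${H_2=H(A-Q)}$ and ${H_3=H(A-P-Q)}$. There is a time interval on which all four vanish. Add to all of them the same small generic function supported in that interval, and the same small positive constant. Such perturbations are non-degenerate and give cofinal families in the four direct limits. So it is enough to treat the perturbed Hamiltonians, which we denote by the same letters. We use one almost complex structure throughout.

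Monotone paths in the square of Hamiltonians ${H(A-s_1P-s_2Q)}$, ${0\le s_1,s_2\le1}$, define chain maps ${i_l:CF(H_0)\to CF(H_l)}$ and ${j_l:CF(H_l)\to CF(H_3)}$ for ${l=1,2}$. They also define a homotopy $\kappa$ with ${\partial\kappa+\kappa\partial=j_1i_1-j_2i_2}$. On ${\mathcal{C}=\bigoplus_{l=0}^3CF(H_l)}$ we have the differential
\begin{equation*}
D(x_0,x_1,x_2,x_3)=(\partial x_0,\ i_1x_0-\partial x_1,\ i_2x_0-\partial x_2,\ j_1x_1-j_2x_2+\partial x_3-\kappa x_0).
\end{equation*}
Along a solution for a monotone homotopy, the action drops by at least the energy. So ${D=D_0+D_+}$, where $D_0$ preserves the action and $D_+$ lowers it. By Gromov compactness, $D_+$ lowers it by at least some ${\delta>0}$. Only solutions independent of $s$ contribute to $D_0$. Hence ${(\mathcal{C},D_0)}$ splits into blocks, one for each capped loop ${[u,x]}$ which is an orbit of some $H_l$.

\begin{Claim}
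Every block is acyclic.
\end{Claim}

During the time interval of the variable entry, all four flows preserve $Q$, because ${\{P,Q\}=0}$. So during this interval, $x$ either stays in ${\supp(Q)}$ or stays outside it.

In the first case ${H_0=H_1}$ and ${H_2=H_3}$ near the graph of $x$. The constant cylinder over a non-degenerate orbit is regular, so $i_1$ and $j_2$ induce isomorphisms on the block. The block therefore has an acyclic subcomplex, formed by the components $2$ and $3$, with acyclic quotient. In the second case ${H_0=H_2}$ and ${H_1=H_3}$ near the graph of $x$, and we argue in the same way with $i_2$ and $j_1$. This proves the claim.

Choose a contraction $\lambda_0$ of $D_0$, block by block. Then ${D\lambda_0+\lambda_0D=\mathrm{id}+N}$, where $N$ lowers the action by at least $\delta$. This chain map is null-homotopic, and by completeness it is invertible on every ${\mathcal{C}^{<q}}$. So every ${\mathcal{C}^{<q}}$ is acyclic, and so is ${\mathcal{C}^{<q}/\mathcal{C}^{<p}}$.

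Now represent ${z_1,z_2}$ by cycles ${y_1,y_2}$ in the window $I$, and choose $y_3$ with ${j_1y_1-j_2y_2+\partial y_3=0}$. Then ${(0,y_1,y_2,y_3)}$ is a cycle for $D$, so it equals ${D(x_0,x_1,x_2,x_3)}$ for some chain. This means that $x_0$ is a cycle and that ${i_lx_0}$ is homologous to $y_l$ for ${l=1,2}$.
\done

\subsection{Proof of Lemma 2.3}
Let ${z\in HF^I([W_1,Y,2W_2,Y])}$, and put ${V=E(1-a_1-2a_2)}$. Then
\begin{equation*}
W_1\ge W,\qquad 2W_2\ge W_2\ge W\ge V,\qquad 2W_2-V=E(1+a_1)\ge E .
\end{equation*}
The Hamiltonian ${[W,Y,W,Y]}$ has the form ${H^{(2)}}$ with ${\phi_H=\phi_Y\phi_W}$. Let $z'$ be the image of $z$ in its Floer homology. Since ${d>w_2(H)}$, the classes $z'$ and ${Rz'}$ have the same image in ${HF^I([W,Y,W,Y]-d)}$. Hence they have the same image in
\begin{equation}\label{target}
HF^I([V,Y,W,Y]-d) .
\end{equation}
But ${Rz'}$ comes from ${Rz\in HF^I([2W_2,Y,W_1,Y])}$, and this group maps to zero in (\ref{target}) by (\ref{zero}), because ${2W_2\ge V+E}$. So $z$ vanishes in (\ref{target}).

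Apply Lemma 2.2 to the first entry, with ${A=E}$, ${P=Ea_1}$ and ${Q=2Ea_2}$. (Subtracting $d$ only shifts the window.) It shows that the image of $z$ in ${HF^I([W_1,Y,W,Y]-d)}$ comes from ${HF^I([E,Y,W,Y]-d)}$. By (\ref{zero}), $z$ vanishes in ${HF^I([0,Y,W,Y]-d)}$.

Next apply Lemma 2.2 to the third entry, with ${A=E}$, ${P=Ea_2}$ and ${Q=Ea_1}$. It shows that the image of $z$ in ${HF^I([0,Y,W_2,Y]-d)}$ comes from ${HF^I([0,Y,E,Y]-d)}$. By (\ref{zero}) again, $z$ vanishes in ${HF^I([0,Y,0,Y]-d)}$.
\done

\subsection{Proof of Lemma 2.4}
Fix a compatible almost complex structure $J$ on $M$, and lift it and its metric to $\widehat{M}$. Put ${\mu=\max|df|}$. By the monotonicity lemma \cite{H}, there are ${0<r_0\le\frac{1}{2\mu}}$ and ${\hbar>0}$ with the following property. A non-constant compact connected $J$-holomorphic curve, which passes through the centre of a ball of radius $r_0$ and has no boundary in that ball, has area at least $\hbar$ there. These constants do not depend on the cover. Fix $L$ with
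\begin{equation*}
\hbar\Big(\frac{L-\mu\sqrt{h}}{2}-1\Big)>h ,
\end{equation*}
and let ${m>2L+2}$.

\begin{Claim}
Let $y$ be a regular value of $\hat f$. If ${H:\widehat{M}\to[0,h]}$ is smooth and vanishes on ${\hat f^{-1}([y-L,y+L])}$, then ${c(\xi,H)\le0}$.
\end{Claim}

Take ${\delta>0}$ and a non-degenerate $H'$ with ${|H'-H|\le\delta}$. Let $\chi$ be a non-decreasing function with ${\chi(s)=0}$ for ${s\le0}$ and ${\chi(s)=1}$ for ${s\ge1}$. We compute the PSS map on the plane ${\{-\infty\}\cup(\RR\times S^1)}$ with the Hamiltonian term
\begin{equation*}
\chi(s)H+\chi(s-2)(H'-H),
\end{equation*}
constraining the marked point ${-\infty}$ to the cycle ${\hat f^{-1}(y)}$. If a capped orbit $x$ occurs in the resulting representative of $\xi$, then there is a solution ending at $x$, possibly broken and with sphere bubbles. Let $u$ be its principal component and $\mathcal{E}$ its total energy. The energy identity gives
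\begin{equation*}
\mathcal{A}_{H'}(x)\le\int_{\RR\times S^1}\chi'(s)H(u(s,t))\,ds\,dt+\delta-\mathcal{E} .
\end{equation*}

Suppose that ${\mathcal{A}_{H'}(x)>\delta}$. Then ${\mathcal{E}<h}$, and ${u([0,1]\times S^1)}$ meets ${\{H>0\}}$. Choose ${s_0\in(1,2)}$ such that ${\int_0^1|\partial_su(s_0,t)|^2dt\le h}$ and no bubble is attached on the circle ${s=s_0}$. Let $\Gamma$ be the restriction of $u$ to ${\{s\le s_0\}}$, together with the bubble trees attached to it. It is connected and joins ${\hat f^{-1}(y)}$ to ${\{H>0\}}$. So ${\hat f(\Gamma)}$ contains one of the arcs ${(y-L,y)}$ and ${(y,y+L)}$.

Over this arc $\Gamma$ is $J$-holomorphic. In particular, the part of the boundary loop ${u(s_0,\cdot)}$ over the arc has length at most ${\sqrt h}$. As the loop is connected, its image under $\hat f$ misses an open subarc of length ${(L-\mu\sqrt h)/2}$. Over this subarc we can place at least ${(L-\mu\sqrt h)/2-1}$ disjoint balls of radius $r_0$ centred on $\Gamma$. Each contributes at least $\hbar$ to the energy, so ${\mathcal{E}>h}$. This is a contradiction.

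Thus ${c(\xi,H')\le\delta}$, and ${c(\xi,H)\le2\delta}$ by (S1). Since $\delta$ is arbitrary, the claim follows.

Now write ${k\circ\hat f=P+Q}$, with $P$ supported over ${(0,m)}$ and $Q$ supported over ${(m,2m)}$. Each of them vanishes over an arc of length $m$, so Claim 3.2 gives ${c(\xi,P)\le0}$ and ${c(\xi,Q)\le0}$. Let ${q>0}$. By (S2), $\xi$ lifts to ${HF^{<q}([P,0,0,0])}$ and to ${HF^{<q}([Q,0,0,0])}$. The two lifts have the same image in ${HF^{<q}(0)}$, since this group injects into ${HF(0)}$. By Lemma 2.2 with ${A=P+Q}$, the class $\xi$ lifts to ${HF^{<q}([P+Q,0,0,0])}$. Hence ${c(\xi,P+Q)\le0}$.
\done

\begin{Rem}
The last step is a max inequality for disjointly supported Hamiltonians. Inequalities of this kind were studied in \cite{HLS,T}.
\end{Rem}

\section{Proof of Theorem 1.2}
\subsection{Proof of Theorem 1.2(1)}
Let $\Sigma$ be a movable hypersurface, displaced by ${\psi=\psi_1}$. Displacement is an open condition. After composing with the flow of a small symplectic vector field, we may assume that the flux ${\beta\in H^1(M;\RR)}$ of ${\{\psi_t\}}$ is rational. Choose a closed tubular neighbourhood $U$ of $\Sigma$ with ${\psi(U)\cap U=\emptyset}$. Let ${f:M\to\RR/\ZZ}$ be a smooth map which equals $\frac12$ outside $U$ and winds once around the circle along each normal segment. Then ${[df]}$ is Poincar\'e dual to $\Sigma$.

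\begin{Claim}
${[df]\cup\beta\ne0}$.
\end{Claim}

Cutting along $\Sigma$ gives an infinite cyclic cover of $M$. It is a chain of connected blocks $M_j$, ${j\in\ZZ}$, each of volume ${v_0=\int_M\omega^n}$. The block $M_j$ is bounded by lifts ${\Sigma_j}$ and ${\Sigma_{j+1}}$ of $\Sigma$. Lift the isotopy and let $\bar\psi$ be its end, which moves points by a bounded distance.

The connected hypersurface ${\bar\psi(\Sigma_0)}$ misses all lifts of $\Sigma$, so it lies in the interior of one block $M_j$. Then ${\bar\psi(\bigcup_{i<0}M_i)}$ contains the blocks $M_i$ with ${i<j}$, misses those with ${i>j}$, and meets $M_j$ in a set of volume strictly between $0$ and $v_0$. So the signed volume swept out by $\Sigma_0$ lies in ${(jv_0,(j+1)v_0)}$ and is not zero. Up to sign, this volume is ${n\int_{\Sigma}\beta\wedge\omega^{n-1}}$. This proves the claim.

\medskip

Since $\beta$ is rational and non-zero, there are a smooth map ${g:M\to\RR/\ZZ}$ and ${\epsilon>0}$ such that the flow of the symplectic vector field $X_g$ up to time $\epsilon$ has flux $\beta$. Let $T$ be its time $\epsilon$ map. It preserves $g$. A symplectic isotopy with zero flux ends at a Hamiltonian diffeomorphism \cite{B}, so
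\begin{equation*}
\psi=\phi_{\Theta}\circ T
\end{equation*}
for some Hamiltonian $\Theta$. Fix a smooth ${a:\RR/\ZZ\to[0,1]}$ with ${a=1}$ near $0$ and ${a=0}$ near $\frac12$, and put
\begin{gather*}
a_1=a\circ f,\qquad a_2=a_1\circ\psi^{-1},\qquad b=a\circ g,\\
v=\max|dg(X_{a_1\circ T^{-1}})|,\qquad \lambda=2+2\epsilon(1+v) .
\end{gather*}
The supports of $a_1$ and $a_2$ lie in $U$ and ${\psi(U)}$, so they are disjoint. The functions in the theorem are
\begin{equation*}
F=-(a_1+a_2),\qquad G=2\lambda b .
\end{equation*}

Fix ${E\ge1}$ and let ${\phi=\phi_G^E\phi_F^E}$. Define ${W_1,W_2,W}$ as in Lemma 2.3, and put
\begin{equation*}
B=\lambda E,\qquad Y=-2B(1-b),\qquad r=1+2vE .
\end{equation*}
Then ${\phi=\phi_Y\phi_W}$, and
\begin{equation}\label{depth}
B\ge2E+\epsilon(r+1) .
\end{equation}

Choose an integer ${m>2r+2}$ so large that Lemma 2.4 applies to both $f$ and $g$ with ${h=4B}$. Let $\widehat{M}$ be a connected finite cover on which $f$ and $g$ lift to maps ${\hat f,\hat g:\widehat{M}\to\RR/2m\ZZ}$. Let $\xi$ and $\eta$ be the classes of regular levels of $\hat f$ and $\hat g$. Pull-back to a finite cover is injective on real cohomology, so by Claim 4.1 their intersection product is non-zero.

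From now on all Floer theory takes place on $\widehat{M}$. We lift the above functions and flows without changing their names, and we write ${\hat\phi=\phi_Y\phi_W\in\Ham(\widehat{M})}$.

\begin{Claim}
${w_2(\hat\phi)\le2\rho(\phi,\Aut(M,\omega))}$.
\end{Claim}

Suppose that ${\phi=\phi_H\phi_K}$ on $M$, with $K$ autonomous. We then have two Hamiltonian paths ending at $\phi$, and they differ by a Hamiltonian loop. The orbits of this loop are homotopic to each other, and one of them is contractible because Floer homology is non-zero. So the lifts of the two paths have the same end. Thus $\hat\phi$ is within distance ${\|H\|}$ of an autonomous diffeomorphism of $\widehat{M}$, and the claim follows from Lemma 2.1.

\medskip

On $\widehat{M}$, the function $b$ is a sum of $2m$ disjointly supported bumps, one around each integer level of $\hat g$. Let $b_0$ be the sum of the two bumps around the levels $0$ and $m$, and put
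\begin{equation*}
Y_0=-B(1-b_0),\qquad H_*=[W_1,Y_0,2W_2,Y_0] .
\end{equation*}
We estimate ${c(\xi,H_*)}$ from both sides.

\begin{Claim}
${c(\xi,H_*)\ge E-w_2(\hat\phi)}$.
\end{Claim}

Let ${d>w_2(\hat\phi)}$, let $I$ have length $E$, and let ${z\in HF^I(H_*)}$. We use Lemma 2.2 with ${A=Y}$, ${P=2B(b-b_0)}$ and ${Q=2Bb_0}$. Note that
\begin{equation*}
A-P=2Y_0,\qquad A-P-Q=-2B,\qquad Y_0\ge2Y_0,\qquad Y_0\ge-2B+E .
\end{equation*}

By (\ref{zero}), $z$ vanishes in ${HF^I([W_1,-2B,2W_2,Y_0])}$. So its image in the group ${HF^I([W_1,2Y_0,2W_2,Y_0])}$ comes from a class
\begin{equation*}
z'\in HF^I([W_1,Y,2W_2,Y_0]) .
\end{equation*}
Likewise, $z'$ vanishes in ${HF^I([W_1,Y,2W_2,-2B])}$. So its image in the group ${HF^I([W_1,Y,2W_2,2Y_0])}$ comes from a class
\begin{equation*}
z''\in HF^I([W_1,Y,2W_2,Y]) .
\end{equation*}
The classes ${z,z',z''}$ have the same image in ${HF^I([W_1,2Y_0,2W_2,2Y_0])}$, and hence in ${HF^I([0,2Y_0,0,2Y_0]-d)}$. The class $z''$ reaches the latter group through ${HF^I([0,Y,0,Y]-d)}$, where it vanishes by Lemma 2.3. We conclude that
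\begin{equation*}
HF^I(H_*)\longrightarrow HF^I([0,2Y_0,0,2Y_0]-d)
\end{equation*}
is zero for every $I$ of length $E$. By (\ref{gap}) and (S2),
\begin{equation*}
c(\xi,H_*)\ge c(\xi,4Y_0)-d+E .
\end{equation*}

The function ${-4Y_0}$ is a function of $\hat g$ with values in ${[0,4B]}$, and it vanishes near the levels $0$ and $m$. Lemma 2.4 gives ${c(\eta,-4Y_0)\le0}$. By (S3),
\begin{equation*}
0=c(\xi*\eta,0)\le c(\xi,4Y_0)+c(\eta,-4Y_0)\le c(\xi,4Y_0) .
\end{equation*}
Letting $d$ decrease to ${w_2(\hat\phi)}$ proves the claim.

\begin{Claim}
${c(\xi,H_*)\le2\epsilon+\|\Theta\|}$.
\end{Claim}

Put ${W'=W_1\circ T^{-1}}$, so that ${\cl{2W_2}=\cl{\Theta}\cl{2W'}\cl{\Theta}^{-1}}$. Removing the factors ${\cl{\Theta}^{\pm1}}$ by (\ref{erase}), we obtain
\begin{equation}\label{first}
c(\xi,H_*)\le c(\xi,x)+\|\Theta\|,\qquad x=\cl{Y_0}\cl{2W'}\cl{Y_0}\cl{W_1} .
\end{equation}

We now replace $T$ by a Hamiltonian diffeomorphism. For ${s>0}$, let ${N_s\subset\widehat{M}}$ be the open set where the distance from $\hat g$ to ${\{0,m\}}$ is less than $s$. Since ${m>2r+2}$, there is a smooth function $\zeta$ on ${\RR/2m\ZZ}$ such that
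\begin{equation*}
\zeta(y)=\zeta(m+y)=\epsilon y\quad\textrm{for }|y|\le r,\qquad |\zeta|\le\epsilon(r+1) .
\end{equation*}
Put ${Z=\zeta\circ\hat g}$ and ${W''=W_1\circ\phi_Z^{-1}}$. Both $\phi_Z$ and $T$ preserve $\hat g$, and they agree on $N_r$. Hence ${W''=W'}$ on $N_r$.

The path ${\phi_{2W'}^t\phi_{2W''}^{-t}}$ is generated by
\begin{equation*}
K_t=2(W'-W'')\circ\phi_{2W'}^{-t},
\end{equation*}
and ${K\sharp2W''=2W'}$. Since $W'$ and $W''$ take values in ${[0,E]}$, we have ${K_t\le2E}$. The flow of ${2W'}$ changes $\hat g$ at speed at most ${2vE=r-1}$, so ${K_t=0}$ on $N_1$ for ${0\le t\le1}$. We have ${\cl{2W'}=\cl{K}\cl{Z}\cl{2W_1}\cl{-Z}}$, and the functions $Z$ and $Y_0$ Poisson commute. Therefore
\begin{equation*}
x=\cl{Y_0\sharp K\sharp Z}\,\cl{2W_1}\,\cl{Y_0-Z}\,\cl{W_1} .
\end{equation*}
(As usual, Hamiltonians on ${[0,1]\times\widehat{M}}$ are made periodic by reparametrizing time.)

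The flows of $Y_0$ and $K$ preserve $N_1$ and its complement. On $N_1$ we have ${Y_0\le0}$, ${K=0}$ and ${|Z|\le\epsilon}$. Outside $N_1$ we have ${Y_0=-B}$, ${K\le2E}$ and ${|Z|\le\epsilon(r+1)}$. By (\ref{depth}), it follows that
\begin{equation*}
Y_0\sharp K\sharp Z\le\epsilon,\qquad Y_0-Z\le\epsilon
\end{equation*}
everywhere. Removing these two factors by (\ref{erase}) gives ${c(\xi,x)\le2\epsilon+c(\xi,3W_1)}$.

Finally, ${3W_1}$ is a function of $\hat f$ with values in ${[0,4B]}$, and it vanishes near all integer levels. So ${c(\xi,3W_1)\le0}$ by Lemma 2.4. Together with (\ref{first}), this proves the claim.

\medskip

Claims 4.2, 4.3 and 4.4 give
\begin{equation*}
2\rho\big(\phi_G^E\phi_F^E,\Aut(M,\omega)\big)\ge w_2(\hat\phi)\ge E-2\epsilon-\|\Theta\|
\end{equation*}
for every ${E\ge1}$. The cover depends on $E$, but $F$, $G$, $\epsilon$ and $\Theta$ do not. So the theorem holds with ${C=\epsilon+\frac12\|\Theta\|+\frac12}$.
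\done

\subsection{Proof of Theorem 1.2(2)}
(a) Let $X$ be the vector field, and let $\Sigma$ be a component of the hypersurface. It is cooriented by $X$, and the flow of $X$ displaces it for small positive times. The closed form ${\iota_X\omega^n}$ restricts to a volume form on $\Sigma$. By Stokes' theorem, $\Sigma$ does not separate $M$. So it is movable.

\medskip

(b) By Hodge theory, $M$ has a closed holomorphic one-form ${\theta\ne0}$. Put ${\alpha_0=\mathrm{Re}\,\theta}$. This form is harmonic, so ${[\alpha_0]\ne0}$. The vector field $X$ defined by ${\iota_X\omega=\mathrm{Im}\,\theta}$ is symplectic, and ${|\alpha_0(X)|=|\alpha_0|^2}$. So ${\alpha_0(X)\ne0}$ outside the zero set $\mathcal{Z}$ of $\theta$. We make the class of $\alpha_0$ rational while keeping this property.

A holomorphic function is locally constant on its critical set. So at each point of $\mathcal{Z}$, the form $\theta$ has a unique germ of primitive which vanishes on $\mathcal{Z}$. These germs glue, and hence $\alpha_0$ is exact on a compact neighbourhood $\mathcal{N}$ of $\mathcal{Z}$ with smooth boundary.

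The kernel of ${H^1(M;\RR)\to H^1(\mathcal{N};\RR)}$ is defined over $\mathbb{Q}$ and contains ${[\alpha_0]}$. It is spanned by the classes of closed forms ${\alpha_1,\dots,\alpha_l}$ which vanish on a smaller open neighbourhood $\mathcal{N}'$ of $\mathcal{Z}$. So there are arbitrarily small ${t_1,\dots,t_l}$ such that
\begin{equation*}
\alpha=\alpha_0+t_1\alpha_1+\dots+t_l\alpha_l
\end{equation*}
has a non-zero rational class. We have ${\alpha=\alpha_0}$ on $\mathcal{N}'$, and ${|\alpha_0(X)|}$ has a positive lower bound outside $\mathcal{N}'$. If the $t_i$ are small enough, it follows that ${\alpha(X)\ne0}$ outside $\mathcal{Z}$, while ${\alpha=0}$ on $\mathcal{Z}$.

A positive multiple of $\alpha$ is the differential of a surjective map ${M\to\RR/\ZZ}$. A regular level of this map misses $\mathcal{Z}$, so it is transverse to $X$. Now (a) applies.

\medskip

(c) Since $\gamma$ is non-separating, the surface has a closed one-form $\beta$ with non-zero period over $\gamma$. After adding an exact form, we may assume that $\beta$ is nowhere zero on ${T\gamma}$. Define a symplectic vector field $X$ by ${\iota_X\omega=\pi^*\beta}$, and let $u$ be a local defining function of $\gamma$. At a point of ${\pi^{-1}(\gamma)}$, the forms ${\pi^*du}$ and ${\pi^*\beta}$ are a basis of the annihilator of ${\ker d\pi}$. Since ${\ker d\pi}$ is symplectic, the pairing dual to $\omega$ is non-degenerate on this annihilator. Hence ${\pi^*du(X)\ne0}$. So $X$ is transverse to ${\pi^{-1}(\gamma)}$, and (a) applies.

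\medskip

(d) If ${\Sigma\subset M'}$ is movable, then so is ${\Sigma\times N}$.
\done

\end{document}
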